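\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Cr}{C_{\mathrm{r}}^{\ast}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Group C$^{\ast}$-Algebras Without the Approximation Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grothendieck's approximation property holds for the C$^{\ast}$-algebras of amenable groups and for the reduced C$^{\ast}$-algebras of free and word-hyperbolic groups. Its operator space variant is known to fail for higher rank lattices, but this leaves open whether the C$^{\ast}$-algebra of a discrete group can fail the Banach space property itself. We prove that the full C$^{\ast}$-algebra of every group with a non-Abelian free subgroup does so. We also construct a finitely generated exact sofic group whose reduced C$^{\ast}$-algebra, Fourier algebra, and non-commutative $L^{p}$-spaces with $p\neq2$ all fail the approximation property. A finite version of the construction shows that no Schatten class $S_{p}$ with $p\neq2$ has the uniform approximation property.
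\end{abstract}


\maketitle

\section*{Introduction}

A basic question about an infinite-dimensional Banach space is whether it can be recovered from finite-dimensional data. Following Grothendieck \cite{Grothendieck55}, a Banach space has the \emph{approximation property} if its identity map can be approximated, uniformly on compact sets, by operators of finite rank. Every space with a Schauder basis has this property. The first space without it was built by Enflo \cite{Enflo73}, whose construction was simplified by Davie \cite{Davie73}. Szankowski \cite{Szankowski81} later showed that the non-separable C$^{\ast}$-algebra $\mathcal{B}(\ell^{2})$ is another example.

Among the most studied separable C$^{\ast}$-algebras are the full and reduced algebras $C^{\ast}(\Gamma)$ and $\Cr(\Gamma)$ of a countable group $\Gamma$. For amenable groups they are nuclear, and so have the approximation property. Haagerup \cite{Haagerup79} established the property for the reduced algebra of the free group $\mathbb{F}_{d}$, and Ozawa's theorem \cite{Ozawa08} covers all word-hyperbolic groups. These results fit into the theory of Haagerup and Kraus \cite{HaagerupKraus94}, who characterized the groups for which $\Cr(\Gamma)$ has the stronger \emph{operator space} approximation property. Lafforgue and de la Salle \cite{LafforgueDeLaSalle11} proved that this stronger property fails for $\mathrm{SL}_{3}(\mathbb{Z})$, and obtained similar results for non-commutative $L^{p}$-spaces; see also \cite{DeLaatDeLaSalle18}.

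These negative results use matrix coefficients, and they do not exclude approximation in the Banach space sense. To the best of our knowledge, no discrete group has been shown to have a full or a reduced C$^{\ast}$-algebra without the approximation property; compare \cite{DeLaSalle22} for the reduced case. We settle both problems. In the first theorem, $\mathcal{L}\Gamma$ denotes the group von Neumann algebra.

\begin{introtheorem}\label{ReducedTheorem}
There is a finitely generated, exact, sofic group $G$ with the following property. For every discrete group $\Gamma$ containing $G$, neither $\Cr(\Gamma)$ nor any of the spaces $L^{p}(\mathcal{L}\Gamma)$ with $1\leq p\leq\infty$, $p\neq2$, has the approximation property.
\end{introtheorem}

In particular, a separable exact C$^{\ast}$-algebra need not have a Schauder basis. The group $G$ is an amalgam of two free products of finite groups, and such free products are weakly amenable \cite{BozejkoPicardello93}. Hence the approximation property of Haagerup and Kraus is not preserved by amalgamated free products.

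For the full algebra, the failure already occurs for free groups.

\begin{introtheorem}\label{FullTheorem}
If a discrete group $\Gamma$ contains a non-Abelian free subgroup, then $C^{\ast}(\Gamma)$ does not have the approximation property. This applies in particular to $C^{\ast}(\mathbb{F}_{d})$ for every $d\geq2$.
\end{introtheorem}

Our third result is of a local nature. Pe\l czy\'nski and Rosenthal \cite{PelczynskiRosenthal75} showed that commutative $L^{p}$-spaces have the \emph{uniform} approximation property. Szankowski \cite{Szankowski84} proved that the Schatten class $S_{p}$ fails it when $p>80$, which left the problem of reaching all $p\neq2$ (see \cite{PisierXu03}).

\begin{introtheorem}\label{SchattenTheorem}
For every $1\leq p<\infty$ with $p\neq2$, the Schatten class $S_{p}$ does not have the uniform approximation property.
\end{introtheorem}

Our argument has a loose parallel in Klisse's proof \cite{Klisse26} that word-lengths on $(\mathbb{Z}/2\mathbb{Z})\wr\mathbb{F}_{d}$ do not give compact quantum metric spaces; an amenable example has since been found by Austad and Kyed \cite{AustadKyed26}. By \cite[Theorem 3.1]{Kaad23}, this too is a failure of finite-dimensional approximation. Klisse averages commuting involutions, the lamp toggles, over growing spheres. Characters of the lamp group detect these averages at full strength. Their commutators with the Dirac operator, however, are controlled by star-shaped pieces that cost only the square root of their size, and the resulting series is geometric.

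Our estimates have a similar shape, with the difference of two consecutive sphere averages in place of the commutator. Lamplighter groups over $\mathbb{F}_{d}$ have the property of Haagerup and Kraus, so the lamps have to be arranged differently. We let them commute only within a star, and we cut each sphere into stars in two ways, once towards the previous sphere and once towards the next. An amalgamated free product contains any such configuration.

Several ideas are borrowed. Telescoping traces go back to \cite{Enflo73}, and the splitting of a finite Abelian group into two parts with nearly equal Fourier transforms is the device of \cite{Davie73}. Cauchy sequences of averages on groups are central to \cite{Lafforgue08,LafforgueDeLaSalle11}. As in \cite{Osajda18}, we obtain finite quotients from Agol's theorem \cite{Agol13}. Theorem \ref{FullTheorem} also needs an operator-valued relative of the dense model theorem of Green and Tao \cite{GreenTao08}, which we prove by the duality method of \cite{Gowers10,RTTV08}. Our arguments do not decide the case of $\Cr(\mathrm{SL}_{3}(\mathbb{Z}))$.

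\section{Preliminaries and notation}

\subsection{General notation}

The natural numbers $\mathbb{N}$ include $0$. A finite set $E$ has cardinality $\#E$, and $\E_{x\in E}$ is the uniform average over $E$. Neutral elements of groups are written $e$. The bounded operators on a Banach space $X$ form the space $\mathcal{B}(X)$, and $p'$ is the exponent conjugate to $p$.

A \emph{lamp group} is a finite direct sum $A$ of copies of $\mathbb{Z}/2\mathbb{Z}$. Its characters $\chi\in\widehat{A}$ take the values $\pm1$. For non-empty subsets $Y^{-},Y^{+}\subseteq A$ we put
\[
\eta(Y^{-},Y^{+}):=\max_{\chi\in\widehat{A}}\left|\E_{a\in Y^{+}}\chi(a)-\E_{a\in Y^{-}}\chi(a)\right|.
\]

\subsection{Approximation properties}

\begin{definition}
A Banach space $X$ has the \emph{approximation property} if for every compact $K\subseteq X$ and every $\delta>0$ there is a finite rank operator $T\in\mathcal{B}(X)$ with $\Vert Tx-x\Vert\leq\delta$ for all $x\in K$. It has the \emph{uniform approximation property} if there are $C\geq1$ and $\kappa\colon\mathbb{N}\to\mathbb{N}$ such that any $m$ vectors of $X$ are fixed by some operator of norm at most $C$ and rank at most $\kappa(m)$.
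\end{definition}

We call a functional $\beta$ on $\mathcal{B}(X)$ \emph{nuclear} if $\beta(T)=\sum_{i}\omega_{i}(Tz_{i})$ for sequences $z_{i}\in X$ and $\omega_{i}\in X^{\ast}$ with $\sum_{i}\Vert\omega_{i}\Vert\Vert z_{i}\Vert<\infty$. We use the following part of Grothendieck's criterion.

\begin{proposition}[{\cite[Theorem 1.e.4]{LT77}}]\label{Criterion}
If a nuclear functional on $\mathcal{B}(X)$ vanishes on all finite rank operators but not on the identity, then $X$ does not have the approximation property.
\end{proposition}

\subsection{Non-commutative $L^{p}$-spaces}

For a discrete group $\Gamma$, let $\lambda$ be the left-regular representation and $\tau$ the canonical trace on $\mathcal{L}\Gamma$. For $1\leq p<\infty$, the space $L^{p}(\mathcal{L}\Gamma)$ is the completion of $\mathcal{L}\Gamma$ in the norm $\Vert x\Vert_{p}=\tau(|x|^{p})^{1/p}$, and $L^{\infty}(\mathcal{L}\Gamma):=\mathcal{L}\Gamma$. These norms increase with $p$. For $p<\infty$, the pairing $\tau(xy)$ identifies the dual of $L^{p}(\mathcal{L}\Gamma)$ with $L^{p'}(\mathcal{L}\Gamma)$. The space $L^{1}(\mathcal{L}\Gamma)$ is isometric to the Fourier algebra of $\Gamma$.

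In Lemma \ref{DualLemma} we also use Haagerup's spaces $L^{p}(M)$ over an arbitrary von Neumann algebra $M$ (see \cite{Terp81,PisierXu03}). Here $L^{1}(M)$ is isometric to the predual $M_{\ast}$. It carries a contractive functional $\tr$ with $\Vert x\Vert_{p}^{p}=\tr(|x|^{p})$, and $\tr(xy)=\tr(yx)$ for $x\in L^{p}(M)$, $y\in L^{p'}(M)$. Polar decompositions and H\"older's inequality are available as in the tracial case.

\section{Lamp graphs and their realizations}

We begin with the square-root estimate for a single star. The sets in its proof are a variant of the small-bias sets of \cite{AGHP92}.

\begin{lemma}\label{StarLemma}
Let $q$ and $k$ be powers of two, and let $n\geq1$ satisfy $2k\leq q^{n}$. The lamp group $A$ of order $2kq^{2}$ contains disjoint sets $Y^{-}\ni e$ and $Y^{+}$ with
\[
\#Y^{-}=q^{2},\qquad\#Y^{+}=kq^{2},\qquad\eta(Y^{-},Y^{+})\leq\frac{2n}{q}.
\]
If $n<q$, then $Y^{-}$ generates $A$.
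\end{lemma}

\begin{proof}
Let $K$ be the field with $q$ elements and let $Z$ be the lamp group of order $2k$, written additively. Choose an additive surjection $\pi\colon K^{n}\to Z$. The group $A=K\oplus K\oplus Z$ is partitioned by the sets
\[
Y_{z}:=\left\{\left(x,y,z+\pi(xy,x^{2}y,\ldots,x^{n}y)\right)\mid x,y\in K\right\},\qquad z\in Z.
\]
Let $Y^{-}:=Y_{0}$, and let $Y^{+}$ be the union of any $k$ of the other sets.

Consider a character $\chi=(\chi_{1},\chi_{2},\chi_{3})\neq1$ of $A$. If $\chi_{3}=1$, its average over each $Y_{z}$ is zero. Otherwise, fix a non-trivial additive character $\psi$ of $K$ and write $\chi_{2}(y)=\psi(b_{0}y)$ and $\chi_{3}(\pi(t))=\psi(b_{1}t_{1}+\cdots+b_{n}t_{n})$. Since $\pi$ is surjective, the polynomial $P(x):=\sum_{j=0}^{n}b_{j}x^{j}$ is non-zero. Therefore
\[
\left|\E_{a\in Y_{z}}\chi(a)\right|=\left|\E_{x\in K}\chi_{1}(x)\E_{y\in K}\psi(yP(x))\right|\leq\frac{\#\{x\in K\mid P(x)=0\}}{q}\leq\frac{n}{q}.
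\]
This gives the bound on $\eta$. If $n<q$, it also shows that no non-trivial character is trivial on $Y^{-}$.
\end{proof}

\begin{definition}
A \emph{lamp graph} consists of the following data.
\begin{itemize}
\item A graph $\Lambda$ without multiple edges, whose vertex set is a disjoint union of non-empty finite layers $V_{r}$, $r\in\mathbb{N}$, and whose edges join consecutive layers. An edge at $v\in V_{r}$ is an \emph{upper} or \emph{lower} edge of $v$ according as it leads to $V_{r+1}$ or to $V_{r-1}$.
\item Lamp groups $A_{r}$ with disjoint non-empty subsets $Y_{r}^{-},Y_{r}^{+}\subseteq A_{r}$.
\item For each $v\in V_{r}$, a labelling $a_{v}$ that maps the upper edges of $v$ bijectively onto $Y_{r}^{+}$ and, if $r\geq1$, the lower edges of $v$ bijectively onto $Y_{r}^{-}$.
\end{itemize}
The \emph{sphere} $\mathcal{S}_{r}$ is the set of edges between $V_{r}$ and $V_{r+1}$. We put $\eta_{r}:=\eta(Y_{r}^{-},Y_{r}^{+})$, write $\Lambda_{N}$ for the subgraph spanned by $V_{0},\ldots,V_{N}$, and set $\Lambda_{\infty}:=\Lambda$.
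\end{definition}

We need two examples. They are named after the size of $Y_{r}^{-}$ relative to $A_{r}$.

\begin{lemma}\label{Examples}
There are lamp graphs of the following two kinds, in both of which $\Lambda_{N}$ is connected for $2\leq N\leq\infty$.
\begin{enumerate}
\item The \emph{dense} lamp graph has no cycle of length less than $6$. Each set $Y_{r}^{-}$ contains $e$ and generates $A_{r}$, and with $q_{r}:=2^{r+11}$,
\[
\#A_{r}=2^{11}q_{r}^{2},\qquad\#Y_{r}^{+}=2^{10}q_{r}^{2},\qquad\eta_{r}\leq2/q_{r}.
\]
\item The \emph{sparse} lamp graph satisfies, with $q_{r}:=2^{4\cdot3^{r}}$,
\[
\#Y_{r}^{+}=q_{r}^{18},\qquad\eta_{r}\leq34/q_{r}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma \ref{StarLemma} with $(q,k,n)=(q_{r},2^{10},1)$ in the first case and $(q,k,n)=(q_{r},q_{r}^{16},17)$ in the second. It remains to find graphs with the right degrees; the labellings can then be chosen arbitrarily.

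For (2), take $\#V_{r}=q_{r+1}^{2}$ and join all pairs of vertices in consecutive layers. A vertex of $V_{r}$ has $q_{r+2}^{2}=q_{r}^{18}$ upper edges and, if $r\geq1$, it has $q_{r}^{2}$ lower edges.

For (1), let $P_{r}$ be a set of size $2^{12}q_{r}^{4}$, let $K_{r}$ be the field with $2^{10}q_{r}^{2}$ elements, and choose $I_{r}\subseteq K_{r}$ of size $q_{r+1}^{2}=4q_{r}^{2}$. Since $\#P_{r}=\#(I_{r}\times K_{r})$ and $\#P_{r+2}=(\#K_{r})^{2}$, we may view $P_{r}$ as the set of points in $I_{r}\times K_{r}$, and $P_{r+2}$ as the set of non-vertical lines in the plane $K_{r}^{2}$. This defines an incidence relation between $P_{r}$ and $P_{r+2}$. Every point lies on $\#K_{r}$ lines, and every line contains $\#I_{r}$ points. The incidence graph is connected, because points with different first coordinates lie on a common line.

Put $V_{r}:=P_{r}\times P_{r+1}$, and join $(s,t)\in V_{r}$ to $(t,u)\in V_{r+1}$ whenever $s$ and $u$ are incident. The degrees are as required. Inside $\Lambda_{2}$ one can change either coordinate of a vertex of $V_{1}$ while keeping the other, so $\Lambda_{N}$ is connected for $N\geq2$.

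Two distinct vertices of $V_{r}$ have at most one common neighbour in $V_{r+1}$, and have one only if their second coordinates agree. They have at most one common neighbour in $V_{r-1}$, and have one only if their first coordinates agree. Hence they have at most one common neighbour altogether. Every $4$-cycle has two opposite vertices in the same layer, so there is no $4$-cycle. As $\Lambda$ is bipartite, all cycles have length at least $6$.
\end{proof}

\begin{definition}
A \emph{realization} of $\Lambda_{N}$ in a group $\Gamma$ is a map $\theta$ from the edges of $\Lambda_{N}$ to $\Gamma$ with the following property. For every vertex $v\in V_{r}$ of $\Lambda_{N}$ there are $g_{v}\in\Gamma$ and an injective homomorphism $j_{v}\colon A_{r}\to\Gamma$ such that
\[
\theta(\varepsilon)=g_{v}\,j_{v}(a_{v}(\varepsilon))\qquad\text{for all edges }\varepsilon\text{ of }\Lambda_{N}\text{ at }v.
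\]
\end{definition}

Thus every star is placed inside a coset of a lamp group. These requirements can always be met simultaneously.

\begin{proposition}\label{Realization}
Let $\Lambda$ be a lamp graph and $2\leq N\leq\infty$. If $\Lambda_{N}$ is connected, it has a realization in a countable exact group $G_{N}$, which is an amalgam of two free products of lamp groups.
\end{proposition}

\begin{proof}
For a vertex $v\in V_{r}$ of $\Lambda_{N}$, let $A_{v}$ be a copy of $A_{r}$, regard $a_{v}$ as taking values in $A_{v}$, and call $r\bmod2$ the parity of $v$. For $i\in\{0,1\}$, let $B_{i}$ be the free product of the groups $A_{v}$ with $v$ of parity $i$. It acts on the tree $\mathcal{T}_{i}$ whose vertices are the elements $b\in B_{i}$ and the cosets $bA_{v}$, with $b$ adjacent to each $bA_{v}$.

For an edge $\varepsilon$, put $h_{i}(\varepsilon):=a_{v}(\varepsilon)\in B_{i}$, where $v$ is its endpoint of parity $i$. For an edge path $\gamma=\varepsilon_{1}\cdots\varepsilon_{m}$, put $h_{i}(\gamma):=h_{i}(\varepsilon_{1})\cdots h_{i}(\varepsilon_{m})$. Since $h_{i}(\varepsilon)^{2}=e$, this depends only on the homotopy class of $\gamma$. Fixing $o\in V_{0}$, we obtain homomorphisms $h_{i}\colon F\to B_{i}$ from $F:=\pi_{1}(\Lambda_{N},o)$.

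We claim that they are injective. The vertices of the universal covering tree $\widetilde{\Lambda}_{N}$ are the homotopy classes of paths $\gamma$ starting at $o$. Define
\[
\iota_{i}(\gamma):=\begin{cases}
h_{i}(\gamma)A_{v}, & \text{if }\gamma\text{ ends at a vertex }v\text{ of parity }i,\\
h_{i}(\gamma), & \text{otherwise.}
\end{cases}
\]
In the first case, the neighbours $\gamma\varepsilon$ of $\gamma$ are sent to the elements $h_{i}(\gamma)a_{v}(\varepsilon)$. These are distinct because $a_{v}$ is injective. In the second case, they are sent to the cosets $h_{i}(\gamma)A_{w}$, where $w$ is the far endpoint of $\varepsilon$. These are distinct because $\Lambda$ has no multiple edges. So $\iota_{i}\colon\widetilde{\Lambda}_{N}\to\mathcal{T}_{i}$ is a locally injective morphism of trees, and hence an embedding. It satisfies $\iota_{i}(f\gamma)=h_{i}(f)\iota_{i}(\gamma)$ for $f\in F$. As $F$ acts freely on $\widetilde{\Lambda}_{N}$, the claim follows.

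We can therefore form the amalgamated free product
\[
G_{N}:=B_{0}\ast_{F}B_{1}
\]
along $h_{0}$ and $h_{1}$, and it contains every $A_{v}$. It is exact, since free products of exact groups, with or without amalgamation, are exact \cite{Dykema04}.

For a vertex $v$, put $g_{v}:=h_{1}(\gamma)^{-1}h_{0}(\gamma)$, where $\gamma$ is a path from $o$ to $v$. The choice of $\gamma$ is irrelevant, because $h_{0}(f)=h_{1}(f)$ in $G_{N}$ for $f\in F$. If $\varepsilon$ joins an even vertex $v$ to an odd vertex $w$, the path $\gamma\varepsilon$ gives $g_{w}=a_{w}(\varepsilon)g_{v}a_{v}(\varepsilon)$. Hence
\[
\theta(\varepsilon):=g_{v}a_{v}(\varepsilon)=g_{w}\left(g_{w}^{-1}a_{w}(\varepsilon)g_{w}\right)
\]
is a realization, with $j_{v}(a)=a$ at even vertices and $j_{w}(a)=g_{w}^{-1}ag_{w}$ at odd ones.
\end{proof}

For the next proposition we use Agol's theorem \cite[Theorem 1.1]{Agol13}, combined with the work of Haglund and Wise \cite{HaglundWise08}, in the following form: a word-hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex is residually finite. It is needed only for soficity and for Theorem \ref{SchattenTheorem}.

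\begin{proposition}\label{FiniteRealization}
Let $\Lambda$ be the dense lamp graph. For $2\leq N<\infty$, the graph $\Lambda_{N}$ has a realization in a finite group. Moreover, $G_{\infty}$ is finitely generated and sofic.
\end{proposition}

\begin{proof}
Let $N<\infty$, and keep the notation of the previous proof. Form a square complex $\mathcal{X}$ by attaching $(G_{N}\times_{F}\widetilde{\Lambda}_{N})\times[0,1]$ to the forests $G_{N}\times_{B_{i}}\mathcal{T}_{i}$ via
\[
([g,\gamma],i)\mapsto[g,\iota_{i}(\gamma)],\qquad i\in\{0,1\}.
\]
This is a tree of spaces over the Bass--Serre tree of $G_{N}$. All of its vertex and edge spaces are trees, so $\mathcal{X}$ is simply connected. The group $G_{N}$ acts with finitely many orbits of cells, and every vertex stabilizer is trivial or conjugate to some $A_{v}$. The action is therefore proper and cocompact.

An edge of $\mathcal{X}$ either lies in one of the forests or is transverse to them, and every corner of a square has one edge of each kind. So all links are bipartite. They have no multiple edges, since the maps $\iota_{i}$ are injective. Thus cycles in links have length at least $4$.

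Call a vertex of $\mathcal{X}$ \emph{free} if it is a translate of $e\in\mathcal{T}_{0}$ or of $e\in\mathcal{T}_{1}$. By the definition of $\iota_{0}$ and $\iota_{1}$, every square has exactly two free corners, and they are opposite. We compute the link of $e\in\mathcal{T}_{i}$. The forest edges $\{e,A_{v}\}$ correspond to the vertices $v$ of $\Lambda_{N}$ of parity $i$. The transverse edges correspond to the classes $[h_{i}(\gamma)^{-1},\gamma]$, where $\gamma$ ends at a vertex $w$ of parity $1-i$, and there is exactly one class for each $w$. The edges belonging to $v$ and $w$ span a square precisely when $v$ and $w$ are adjacent. Hence the link of a free vertex is $\Lambda_{N}$, whose cycles have length at least $6$.

By the link condition \cite[Theorem II.5.4 and Lemma II.5.6]{BridsonHaefliger99}, $\mathcal{X}$ is a CAT(0) square complex. Now give every square the shape of the hyperbolic rhombus with angle $\pi/3$ at the free corners and $\pi/2$ at the others. This rhombus consists of four triangles with angles $\pi/2,\pi/4,\pi/6$. Cycles in links still have angular length at least $2\pi$, so the new metric is CAT($-1$). Consequently $G_{N}$ is word-hyperbolic, and by Agol's theorem it is residually finite. Composing $\theta$ with a finite quotient map that is injective on every $A_{v}$ gives a realization in a finite group.

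The defining presentations show that $G_{\infty}$ is the direct limit of the groups $G_{N}$. Any finite subset of $G_{\infty}$, together with its partial multiplication, therefore lifts to some $G_{N}$ and then embeds into a finite group. So $G_{\infty}$ is sofic.

Finally, let $H\leq G_{\infty}$ be generated by $\theta(\mathcal{S}_{0})$ and the groups $A_{v}$ with $v\in V_{0}$. Suppose that $\theta(\mathcal{S}_{r-1})\subseteq H$, and let $v\in V_{r}$. Then $g_{v}j_{v}(Y_{r}^{-})\subseteq H$. Since $Y_{r}^{-}$ contains $e$ and generates $A_{r}$, the group $H$ contains $g_{v}$ and $j_{v}(A_{r})$, and hence $A_{v}$. It follows that $\theta(\mathcal{S}_{r})\subseteq H$. By induction, $H=G_{\infty}$.
\end{proof}

\section{Failure of the approximation property}

\subsection{Averages over spheres}\label{Averages}

Throughout this subsection we fix a realization $\theta$ of $\Lambda_{N}$ in a discrete group $\Gamma$ and an exponent $2<p\leq\infty$. We also fix a Banach space $X$, a linear contraction $Q\colon X\to L^{p}(\mathcal{L}\Gamma)$, and a vector $x_{\varepsilon}\in X$ for each edge $\varepsilon$ of $\Lambda_{N}$. For $0\leq r<N$ and $T\in\mathcal{B}(X)$, put
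\[
\beta_{r}(T):=\E_{\varepsilon\in\mathcal{S}_{r}}\tau\left(\lambda_{\theta(\varepsilon)}^{\ast}QTx_{\varepsilon}\right),\qquad M_{r}:=\max_{\varepsilon\in\mathcal{S}_{r}}\Vert x_{\varepsilon}\Vert.
\]
For $1\leq r<N$ and $v\in V_{r}$, write $x_{v,a}:=x_{\varepsilon}$ if $a_{v}(\varepsilon)=a$. For $\chi\in\widehat{A}_{r}$, define
\[
z_{v,\chi}:=\E_{a\in Y_{r}^{+}}\chi(a)x_{v,a}-\E_{a\in Y_{r}^{-}}\chi(a)x_{v,a},\qquad u_{v,\chi}:=\sum_{a\in A_{r}}\chi(a)\lambda_{g_{v}j_{v}(a)},
\]
and set $\Delta_{r}:=(\#A_{r})^{1/p}\max\{\Vert z_{v,\chi}\Vert\mid v\in V_{r},\chi\in\widehat{A}_{r}\}$.

\begin{lemma}\label{DifferenceLemma}
For $1\leq r<N$ and $T\in\mathcal{B}(X)$,
\begin{equation}\label{eq:Difference}
\beta_{r}(T)-\beta_{r-1}(T)=\E_{v\in V_{r}}\E_{\chi\in\widehat{A}_{r}}\tau\left(u_{v,\chi}^{\ast}QTz_{v,\chi}\right).
\end{equation}
Moreover, $\Vert u_{v,\chi}\Vert_{p'}=(\#A_{r})^{1/p}$, and hence $|\beta_{r}(T)-\beta_{r-1}(T)|\leq\Delta_{r}\Vert T\Vert$.
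\end{lemma}

\begin{proof}
For every edge $\varepsilon$ at $v$, orthogonality of characters gives $\E_{\chi}\chi(a_{v}(\varepsilon))u_{v,\chi}=\lambda_{\theta(\varepsilon)}$. The inner average in \eqref{eq:Difference} is therefore the average of $\tau(\lambda_{\theta(\varepsilon)}^{\ast}QTx_{\varepsilon})$ over the upper edges of $v$, minus its average over the lower edges. As $v$ runs through $V_{r}$, the sets of upper edges partition $\mathcal{S}_{r}$ into parts of equal size, and the sets of lower edges do the same for $\mathcal{S}_{r-1}$. This proves \eqref{eq:Difference}.

Since $j_{v}$ is injective, $(\#A_{r})^{-1}\lambda_{g_{v}}^{\ast}u_{v,\chi}$ is a projection of trace $(\#A_{r})^{-1}$. This gives the norm of $u_{v,\chi}$, and H\"older's inequality gives the last assertion.
\end{proof}

\begin{lemma}\label{RankLemma}
If $T\in\mathcal{B}(X)$ has finite rank $k$, then $|\beta_{r}(T)|\leq k\Vert T\Vert M_{r}(\#Y_{r}^{+})^{-1/2}$ for $0\leq r<N$.
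\end{lemma}

\begin{proof}
Using an Auerbach basis of the range, write $T$ as a sum of $k$ operators $x\mapsto\omega(x)b$ with $\Vert\omega\Vert\leq\Vert T\Vert$ and $\Vert b\Vert=1$. We have $|\omega(x_{\varepsilon})|\leq\Vert T\Vert M_{r}$ on $\mathcal{S}_{r}$, and $\Vert Qb\Vert_{2}\leq1$. The elements $\theta(\varepsilon)$ belonging to the upper edges of a vertex $v\in V_{r}$ are distinct. By the inequalities of Bessel and Cauchy--Schwarz, the average of $|\tau(\lambda_{\theta(\varepsilon)}^{\ast}Qb)|$ over these edges is at most $(\#Y_{r}^{+})^{-1/2}$. Now average over $v$.
\end{proof}

\begin{proposition}\label{LimitProposition}
Suppose that $N=\infty$, that $\sum_{r\geq1}\Delta_{r}<\infty$, and that $M_{r}(\#Y_{r}^{+})^{-1/2}\to0$. Then $\beta:=\lim_{r}\beta_{r}$ is a nuclear functional on $\mathcal{B}(X)$ that vanishes on all finite rank operators.
\end{proposition}

\begin{proof}
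Write $\beta=\beta_{0}+\sum_{r\geq1}(\beta_{r}-\beta_{r-1})$ and insert \eqref{eq:Difference}. This is a nuclear representation with $\sum_{i}\Vert\omega_{i}\Vert\Vert z_{i}\Vert\leq M_{0}+\sum_{r}\Delta_{r}$. The second assertion follows from Lemma \ref{RankLemma}.
\end{proof}

\subsection{Passing from one sphere to the next}

In the reduced algebra we will simply take $x_{\varepsilon}=\lambda_{\theta(\varepsilon)}$. Lifts of these elements to a free group no longer satisfy the relations of the lamp groups, so for Theorem \ref{FullTheorem} the vectors $x_{\varepsilon}$ have to be built inductively. In the next two lemmas, $A$ is a lamp group, $Y^{-},Y^{+}\subseteq A$ are non-empty, and $\eta:=\eta(Y^{-},Y^{+})$.

\begin{lemma}\label{DualLemma}
Let $M$ be a von Neumann algebra, and let $(\rho_{\chi})_{\chi\in\widehat{A}}$ be elements of $M_{\ast}$ with $\sum_{\chi}\Vert\rho_{\chi}\Vert\leq1$. Then $\Phi(a):=\sum_{\chi}\chi(a)\rho_{\chi}$ satisfies
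\[
\left(\E_{a\in Y^{-}}\Vert\Phi(a)\Vert\right)^{2}\leq\E_{a\in Y^{+}}\Vert\Phi(a)\Vert+\eta.
\]
\end{lemma}

\begin{proof}
Identify $M_{\ast}$ with $L^{1}(M)$. By polar decomposition, $\rho_{\chi}=\xi_{\chi}^{\ast}\zeta_{\chi}$, where $\xi_{\chi},\zeta_{\chi}\in L^{2}(M)$ and $\Vert\xi_{\chi}\Vert_{2}^{2}=\Vert\zeta_{\chi}\Vert_{2}^{2}=\Vert\rho_{\chi}\Vert_{1}$. The positive elements
\[
\xi:=\Big(\sum_{\chi}\xi_{\chi}^{\ast}\xi_{\chi}\Big)^{1/2},\qquad\zeta:=\Big(\sum_{\chi}\zeta_{\chi}^{\ast}\zeta_{\chi}\Big)^{1/2}
\]
lie in the unit ball of $L^{2}(M)$. The polar decompositions of the columns $(\xi_{\chi})_{\chi}$ and $(\zeta_{\chi})_{\chi}$ give $s_{\chi},t_{\chi}\in M$ with
\[
\xi_{\chi}=s_{\chi}\xi,\qquad\zeta_{\chi}=t_{\chi}\zeta,\qquad\sum_{\chi}s_{\chi}^{\ast}s_{\chi}\leq1,\qquad\sum_{\chi}t_{\chi}^{\ast}t_{\chi}\leq1.
\]
Thus $\Phi(a)=\xi\Psi(a)\zeta$, where $\Psi(a):=\sum_{\chi}\chi(a)s_{\chi}^{\ast}t_{\chi}$ is a contraction. Put
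\[
\varphi(a):=\Vert\xi^{1/2}\Psi(a)\zeta^{1/2}\Vert_{2}^{2}=\tr\left(\Psi(a)^{\ast}\Phi(a)\right).
\]
H\"older's inequality with exponents $(4,2,4)$ and $(\infty,1)$, respectively, yields
\begin{equation}\label{eq:Comparison}
\Vert\Phi(a)\Vert_{1}^{2}\leq\varphi(a)\leq\Vert\Phi(a)\Vert_{1}.
\end{equation}

Expanding $\Psi$, we find $\varphi=\sum_{\chi,\chi'}c_{\chi,\chi'}\,\chi\chi'$ with
\[
c_{\chi,\chi'}=\tr\left((s_{\chi}\xi s_{\chi'}^{\ast})(t_{\chi'}\zeta t_{\chi}^{\ast})\right).
\]
Using $\sum_{\chi}s_{\chi}^{\ast}s_{\chi}\leq1$ twice gives $\sum_{\chi,\chi'}\Vert s_{\chi}\xi s_{\chi'}^{\ast}\Vert_{2}^{2}\leq\Vert\xi\Vert_{2}^{2}\leq1$, and the same holds for the elements $t_{\chi'}\zeta t_{\chi}^{\ast}$. By the Cauchy--Schwarz inequality, $\sum_{\chi,\chi'}|c_{\chi,\chi'}|\leq1$. So the averages of $\varphi$ over $Y^{-}$ and $Y^{+}$ differ by at most $\eta$. Together with \eqref{eq:Comparison}, this gives
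\[
\left(\E_{a\in Y^{-}}\Vert\Phi(a)\Vert_{1}\right)^{2}\leq\E_{a\in Y^{-}}\varphi(a)\leq\E_{a\in Y^{+}}\varphi(a)+\eta\leq\E_{a\in Y^{+}}\Vert\Phi(a)\Vert_{1}+\eta.\qedhere
\]
\end{proof}

\begin{lemma}\label{ExtensionLemma}
Let $X$ be a C$^{\ast}$-algebra, and let $\delta>0$ satisfy $\eta\leq\delta^{2}$. For every family $(x_{a})_{a\in Y^{-}}$ in the unit ball of $X$, there is a family $(y_{a})_{a\in Y^{+}}$ in $X$ with $\Vert y_{a}\Vert\leq\delta^{-1}$ and
\[
\left\Vert\E_{a\in Y^{+}}\chi(a)y_{a}-\E_{a\in Y^{-}}\chi(a)x_{a}\right\Vert\leq2\delta\qquad\text{for all }\chi\in\widehat{A}.
\]
\end{lemma}

\begin{proof}
In the space $\ell^{\infty}(\widehat{A},X)$, consider the point $\widehat{x}:=(\E_{a\in Y^{-}}\chi(a)x_{a})_{\chi}$ and the convex set $\mathcal{C}$ of all points $(\E_{a\in Y^{+}}\chi(a)y_{a})_{\chi}$ with $\Vert y_{a}\Vert\leq\delta^{-1}$. By the Hahn--Banach theorem,
\[
\operatorname{dist}(\widehat{x},\mathcal{C})=\sup_{\rho}\Big(\operatorname{Re}\rho(\widehat{x})-\sup_{c\in\mathcal{C}}\operatorname{Re}\rho(c)\Big),
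\]
where $\rho=(\rho_{\chi})_{\chi}$ runs through the unit ball of $\ell^{1}(\widehat{A},X^{\ast})$.

Given $\rho$, define $\Phi$ as in Lemma \ref{DualLemma} with $M=X^{\ast\ast}$, and put $t:=\E_{a\in Y^{+}}\Vert\Phi(a)\Vert$. The inner supremum equals $t/\delta$, whereas
\[
\operatorname{Re}\rho(\widehat{x})\leq\E_{a\in Y^{-}}\Vert\Phi(a)\Vert\leq\sqrt{t+\delta^{2}}\leq\delta+t/\delta.
\]
Hence $\operatorname{dist}(\widehat{x},\mathcal{C})\leq\delta<2\delta$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{ReducedTheorem}]
Let $\Lambda$ be the dense lamp graph and $G:=G_{\infty}$. By Propositions \ref{Realization} and \ref{FiniteRealization}, this group is finitely generated, exact and sofic. Every group $\Gamma\supseteq G$ carries a realization $\theta$ of $\Lambda$.

First let $X=L^{p}(\mathcal{L}\Gamma)$ with $2<p\leq\infty$, or let $X=\Cr(\Gamma)$ and $p=\infty$. In Subsection \ref{Averages}, take for $Q$ the inclusion and put $x_{\varepsilon}:=\lambda_{\theta(\varepsilon)}$. Then $M_{r}=1$ and $\beta_{r}(\id)=1$ for all $r$. The element $\lambda_{g_{v}}^{\ast}z_{v,\chi}$ lies in the group algebra of the lamp group $j_{v}(A_{r})$, where the operator norm is the largest modulus of a character value. Hence $\Vert z_{v,\chi}\Vert\leq\eta_{r}$, and Lemma \ref{Examples} gives
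\begin{equation}\label{eq:Geometric}
\Delta_{r}\leq\left(2^{11}q_{r}^{2}\right)^{1/p}\frac{2}{q_{r}}\leq2^{7}q_{r}^{-(1-2/p)}.
\end{equation}
Since $q_{r}=2^{r+11}$ and $p>2$, these bounds form a convergent geometric series. The functional $\beta$ of Proposition \ref{LimitProposition} satisfies $\beta(\id)=1$. By Proposition \ref{Criterion}, $X$ fails the approximation property.

Now let $1\leq p<2$, and let $\beta$ be the functional just constructed for $L^{p'}(\mathcal{L}\Gamma)$. For an operator $T$ on $L^{p}(\mathcal{L}\Gamma)$ with Banach space adjoint $T^{\ast}$, we have $\tau(u^{\ast}T^{\ast}z)=\tau(T(u^{\ast})z)$ for all $u,z\in\mathbb{C}[\Gamma]$. By \eqref{eq:Difference} and \eqref{eq:Geometric}, the functional $T\mapsto\beta(T^{\ast})$ is therefore nuclear. It vanishes on finite rank operators and equals $1$ at the identity, so Proposition \ref{Criterion} applies again.
\end{proof}

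\begin{proof}[Proof of Theorem \ref{FullTheorem}]
Let $\Lambda$ be the sparse lamp graph, and let $\theta$ be a realization of $\Lambda$ in a countable group $H$, as provided by Proposition \ref{Realization}. Put $X:=C^{\ast}(\Gamma)$. By assumption, $\Gamma$ contains a free group $\mathbb{F}_{\infty}$ of countably infinite rank. There is a conditional expectation of $X$ onto $C^{\ast}(\mathbb{F}_{\infty})\subseteq X$, see \cite[Section 2.5]{BrownOzawa08}. Composing it with the $\ast$-homomorphism induced by a surjection $\mathbb{F}_{\infty}\to H$, we obtain a contraction $Q\colon X\to\mathcal{L}H$ under which every $\lambda_{h}$ has a unitary preimage. We use Subsection \ref{Averages} for the group $H$, with $p=\infty$.

For $\varepsilon\in\mathcal{S}_{0}$, choose a unitary $x_{\varepsilon}\in X$ with $Qx_{\varepsilon}=\lambda_{\theta(\varepsilon)}$. Then $M_{0}=1$ and $\beta_{0}(\id)=1$. For $r\geq1$, put $\delta_{r}:=2^{-3^{r}}$, so that $\eta_{r}\leq34\delta_{r}^{4}\leq\delta_{r}^{2}$.

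Suppose that the vectors $x_{\varepsilon}$ have been chosen on $\mathcal{S}_{r-1}$. At every $v\in V_{r}$, apply Lemma \ref{ExtensionLemma}, scaled by $M_{r-1}$, to the vectors on the lower edges of $v$. Assign the resulting vectors to the upper edges of $v$. Each edge of $\mathcal{S}_{r}$ is an upper edge of exactly one vertex, so this defines $x_{\varepsilon}$ on $\mathcal{S}_{r}$, with
\[
M_{r}\leq\delta_{r}^{-1}M_{r-1},\qquad\Delta_{r}\leq2\delta_{r}M_{r-1}.
\]
By induction,
\[
M_{r}\leq2^{(3^{r+1}-3)/2}\leq q_{r},\qquad\Delta_{r}\leq2^{-(3^{r}+1)/2}\leq4^{-r}.
\]
In particular, $M_{r}(\#Y_{r}^{+})^{-1/2}\leq q_{r}^{-8}\to0$, and Proposition \ref{LimitProposition} applies. By Lemma \ref{DifferenceLemma},
\[
|\beta(\id)-1|\leq\sum_{r\geq1}\Delta_{r}\leq\frac{1}{3}.
\]
Thus $\beta(\id)\neq0$, and Proposition \ref{Criterion} shows that $X$ fails the approximation property.
\end{proof}

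\begin{proof}[Proof of Theorem \ref{SchattenTheorem}]
Suppose that $S_{p}$ has the uniform approximation property, with constant $C$ and function $\kappa$. For a finite group $\Gamma$, the space $L^{p}(\mathcal{L}\Gamma)$ is a subspace of $S_{p}$, up to a scaling of the norm. A contractive projection onto it is obtained by compressing to $\ell^{2}(\Gamma)$ and averaging over conjugation by right translations. So all these spaces have the uniform approximation property with the same $C$ and $\kappa$.

Let $\Lambda$ be the dense lamp graph and $s:=\max\{p,p'\}>2$. Choose first $r$, and then $R>r$, such that
\[
C\sum_{j>r}2^{7}q_{j}^{-(1-2/s)}\leq\frac{1}{2},\qquad C\,\kappa(\#\mathcal{S}_{r})\,(\#Y_{R}^{+})^{-1/2}<\frac{1}{2}.
\]
By Proposition \ref{FiniteRealization}, there is a realization $\theta$ of $\Lambda_{R+1}$ in a finite group $\Gamma$. We use Subsection \ref{Averages} with exponent $s$, the space $X=L^{s}(\mathcal{L}\Gamma)$, the map $Q=\id$, and $x_{\varepsilon}=\lambda_{\theta(\varepsilon)}$. Then \eqref{eq:Geometric} holds with $s$ in place of $p$.

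If $p>2$, let $T\in\mathcal{B}(X)$ have norm at most $C$ and rank at most $\kappa(\#\mathcal{S}_{r})$, and fix $\lambda_{\theta(\varepsilon)}$ for all $\varepsilon\in\mathcal{S}_{r}$. If $p<2$, take such an operator on $L^{p}(\mathcal{L}\Gamma)$ that fixes the elements $\lambda_{\theta(\varepsilon)}^{\ast}$ instead, and let $T$ be its adjoint. In both cases $\beta_{r}(T)=1$. Lemma \ref{DifferenceLemma} now gives $|\beta_{R}(T)|\geq1/2$, while Lemma \ref{RankLemma} gives $|\beta_{R}(T)|<1/2$. This is a contradiction.
\end{proof}

By Theorem \ref{FullTheorem} and the Tits alternative, the full C$^{\ast}$-algebra of a finitely generated linear group has the approximation property exactly when the group is amenable. We do not know whether linearity matters here.

\begin{question}
Is a discrete group $\Gamma$ amenable whenever $C^{\ast}(\Gamma)$ has the approximation property?
\end{question}

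\end{document}
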